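\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Xan}{X^{\rm an}}
\newcommand{\Xdiv}{X^{\rm div}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
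\newcommand{\QM}{\operatorname{QM}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dv}{\operatorname{div}}

\title{On K-Stability and Quasi-Monomial Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  K-stability of a toric or reductive variety is governed by convex
  functions on a polytope, or dually by measures on a polyhedral cone
  of valuations. We show that the destabilizers of an arbitrary
  polarized manifold are also of a polyhedral nature: every measure
  computing the stability threshold is carried by quasi-monomial
  valuations, and lives on the cones over countably many dual
  complexes. Consequently, a K\"ahler metric of constant scalar
  curvature exists if and only if the manifold is K-polystable with
  respect to such measures.
\end{abstract}

\maketitle

\section*{Introduction}

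Suppose that a polarized manifold $(X,L)$ has no K\"ahler metric of
constant scalar curvature (cscK metric) in $c_1(L)$. The
Yau--Tian--Donaldson conjecture asks for an algebraic object which is
responsible for this. In the formulation of \cite{Don02} the object is
a test configuration. That formulation is false: J.~Liu \cite{Liu26}
found a K-polystable fivefold without a cscK metric.

Building on \cite{BBJ21,CC21,Li22}, Boucksom and Jonsson \cite{BJ25}
proved that a destabilizing object always exists in a completion of the
space of test configurations. A point of this completion amounts to a
probability measure of finite energy on the Berkovich space of $X$. Such
a measure may be spread over valuations which are not monomial on any
birational model. The uniform criteria of \cite{BJ25,DZ25,Tru26} use
algebraic test objects, but in the borderline case they produce only a
sequence of them and do not describe its limit. The introduction of
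\cite{BJ25} leaves open whether a natural smaller class can replace the
completion in the non-uniform criterion.

There are two situations in which destabilizers are well understood:
\begin{enumerate}
\item For the toric varieties of Donaldson \cite{Don02} and the
  reductive varieties of Alexeev and Katzarkov \cite{AK05}, an
  equivariant degeneration is a convex function on a polytope. Its
  gradient transports the Duistermaat--Heckman measure to the cone of
  invariant valuations. This cone is polyhedral because of the group
  action.
\item For Fano varieties with $L=-K_X$, an optimal destabilizer can be
  taken to be one valuation, and it is quasi-monomial by the work of Xu
  \cite{Xu20} and Blum--Liu--Xu \cite{BLX22}. This rests on the
  boundedness of complements, and it was the step that preceded the
  finite generation theorem of \cite{LXZ22}.
\end{enumerate}
Neither a group nor complements are available for a general
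polarization.

In this paper we prove quasi-monomiality for all polarized manifolds.
Call a measure \emph{skeletal} if it is carried by the cones over
countably many dual complexes of simple normal crossing divisors over
$X$. Our main result, Theorem~\ref{thm:main}, says that the
Monge--Amp\`ere measure of \emph{every} minimizer of the
non-Archimedean Mabuchi functional, twisted by any class, is skeletal.
It follows that every measure computing the stability threshold is
skeletal (Theorem~\ref{thm:optimal}). It also follows that a cscK metric
exists if and only if $(X,L)$ is K-polystable with respect to skeletal
measures (Theorem~\ref{thm:YTD}). No uniformity is required in this
criterion, and no assumption is made on automorphisms.

The proof has two independent parts. The first, Theorem~\ref{thm:qm},
shows that a valuation is quasi-monomial if it minimizes the log
discrepancy plus a difference of two plurisubharmonic functions. This is
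a statement of the type conjectured by Jonsson and Musta\c t\u a
\cite{JM12}; for their conjecture see \cite{Xu20} and the recent
preprint \cite{ZV26}. There the subtracted function comes from a single
ideal, whereas we need an arbitrary one. Our argument uses resultants
and does not depend on those papers.

The Mabuchi functional is not linear in the measure, so
Theorem~\ref{thm:qm} does not apply to its minimizers directly. It does
apply to the measures $\nu_t$ produced by a non-Archimedean analogue of
the K\"ahler--Ricci flow. The second part, Theorem~\ref{thm:comparison},
shows that if the flow starts at a minimizer $\mu$, then
$\nu_t\le(1+O(t))\mu$. It is modeled on the familiar fact that a lower
bound for scalar curvature limits the growth of the volume form under
the Ricci flow.

Section~1 collects what we need from non-Archimedean pluripotential
theory. Section~2 deals with valuations, and Section~3 with the flow and
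the main theorem. The consequences for stability and for cscK metrics
are drawn in Section~4.

\begin{notations}
  $X$ is a smooth complex projective variety of dimension $n$, and
  $\omega$ is an ample class in the real vector space $N^1(X)$, of
  volume $V_\omega=(\omega^n)$. Valuations are real valued and trivial
  on $\bC$. For a log smooth model $(Y,D)$ of $X$, we write $\QM(Y,D)$
  for the set of valuations which are monomial along the strata of $D$.
  It is the cone over the dual complex of $D$. Valuations lying in some
  $\QM(Y,D)$ are \emph{quasi-monomial}.

  Let $d(v)$ be the rational rank of $v$ plus the transcendence degree
  of its residue field. This number is unchanged by algebraic
  extensions and does not increase under restriction to a subfield. On
  $\bC(X)$ one has $d(v)\le n$, with equality if and only if $v$ is
  quasi-monomial. The same holds over any ground field of characteristic
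  zero \cite[\S3]{JM12}.

  The \emph{Gauss extension} of a valuation $w$ to polynomials in
  variables $T_i$ of weights $t_i\in\bR$ is the valuation
  $\sum c_\alpha T^\alpha\mapsto\min_\alpha(w(c_\alpha)+\alpha\cdot t)$.
\end{notations}

\section{Basic definitions and results from \cite{BJ22,BJ23,BJ25}}

Let $\Xan$ be the Berkovich space of $X$ for the trivial absolute value
on $\bC$. It is compact, and it contains the valuations of $\bC(X)$ with
the topology of pointwise convergence. The subset $\Xdiv$ consists of
the valuations $c\operatorname{ord}_E$, where $E$ is a prime divisor
over $X$ and $c\in\bQ_{\ge0}$. The log discrepancy
$A:\Xan\to[0,+\infty]$ is lower semicontinuous, and is infinite at the
points which are not valuations of $\bC(X)$.

The \emph{entropy} of a Radon probability measure $\mu$ on $\Xan$ is
$\Ent(\mu)=\int A\,d\mu$. The measure is \emph{divisorial} if it has
finite support contained in $\Xdiv$. We will use the following facts.

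\smallskip
\noindent\textbf{(F1)} \emph{Psh functions} \cite{BJ22}. The
$\omega$-psh functions are upper semicontinuous on $\Xan$ and finite on
$\{A<\infty\}$. They include the constants and are stable under maxima.
If $u,u'$ are psh for $\omega,\omega'$ and $c,c'>0$, then $cu+c'u'$ is
psh for $c\omega+c'\omega'$. For an ample line bundle $H$, every
$H$-psh function is the limit of a decreasing net of functions
$$
k^{-1}\max\nolimits_l\,(\log|s_l|+c_l),\qquad s_l\in H^0(X,kH),
$$
where the maxima are finite and $\log|s|(w)=-w(s)$. If a net of
$\omega$-psh functions $u_j$ converges to an $\omega$-psh function $u$
on $\Xdiv$, then $\sup(u_j-f)\to\sup(u-f)$ for every continuous $f$.

\smallskip
\noindent\textbf{(F2)} \emph{Energy} \cite{BJ22}. The Monge--Amp\`ere
energy $E_\omega$ is nondecreasing, and $E_\omega(u+c)=E_\omega(u)+c$.
Let $\cE^1(\omega)$ be the set of $\omega$-psh functions on which it is
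finite. The energy of a probability measure,
$$
\|\mu\|_\omega=\sup_{u\in\cE^1(\omega)}\Big(E_\omega(u)-\int u\,d\mu\Big),
$$
is convex and weakly lower semicontinuous. The set $\cM^1$ of measures
of finite energy contains $\delta_w$ whenever $A(w)<\infty$.

Convergence in $\cE^1(\omega)$ means convergence on $\Xdiv$ and of
$E_\omega$. Convergence in $\cM^1$ means weak convergence and
convergence of the energy. The topological space $\cM^1$ does not depend
on $\omega$, and $\int u\,d\mu$ is finite and continuous on
$\cE^1(\omega)\times\cM^1$. The Monge--Amp\`ere operator $\MA_\omega$
is unchanged by adding constants, and maps
$\{u\in\cE^1(\omega):\sup u=0\}$ homeomorphically onto $\cM^1$. We call
$u$ a \emph{potential} of $\MA_\omega(u)$. For $\mu\in\cM^1$, the
functional
$$
J_\mu(u)=\|\mu\|_\omega-E_\omega(u)+\int u\,d\mu\ \ge0
$$
vanishes exactly on the potentials of $\mu$. It tends to $0$ along a
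net $u_j$ if and only if $\MA_\omega(u_j)\to\mu$ in $\cM^1$.

\smallskip
\noindent\textbf{(F3)} \emph{Variation of the class}
\cite[Theorem~A and \S2]{BJ23}. The energy is homogeneous of degree one
in $\omega$. As $\theta\to0$ in $N^1(X)$,
$$
\|\mu\|_{\omega+\theta}=\|\mu\|_\omega+\nabla_\theta\|\mu\|_\omega
+o(|\theta|),
$$
uniformly on sets of bounded energy. The term
$\nabla_\theta\|\mu\|_\omega$ is linear in $\theta$ and continuous in
$\mu\in\cM^1$.

\smallskip
\noindent\textbf{(F4)} \emph{Approximation} \cite[\S3]{BJ23}. Every
$\mu\in\cM^1$ is the limit in $\cM^1$ of a sequence of divisorial
measures $\mu_j$ with $\Ent(\mu_j)\to\Ent(\mu)$.

\smallskip
A finite, convex, lower semicontinuous function on a simplex is
continuous. So on the convex hull of finitely many elements of $\cM^1$,
the topology of $\cM^1$ is the usual one.

\begin{definition}
  For $\theta\in N^1(X)$, $\mu\in\cM^1$ and $u\in\cE^1(\omega)$, put
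  $$
  \beta_\theta(\mu)=\Ent(\mu)+\nabla_\theta\|\mu\|_\omega,\qquad
  M_\theta(u)=\beta_\theta(\MA_\omega(u)).
  $$
  We write $\beta=\beta_{K_X}$. The \emph{stability threshold} is
  $$
  \sigma=\inf\{\beta(\mu)/\|\mu\|_\omega:\ \mu\in\cM^1,\
  \|\mu\|_\omega>0\}.
  $$
\end{definition}

Thus $M_{K_X}$ is the non-Archimedean Mabuchi functional. On a normal
test configuration with reduced central fiber it is the
Donaldson--Futaki invariant, with the sign for which stability means
positivity. On Dirac masses, $\beta$ is the invariant of Dervan and
Legendre \cite{DL23}. The number $\sigma$ is the divisorial stability
threshold of \cite{BJ23}, and it is finite.

Let $\omega=c_1(L)$. A \emph{measure of product type} is the
Monge--Amp\`ere measure of a real product test configuration, that is,
one defined by a real one-parameter subgroup of a torus in
$\operatorname{Aut}(X,L)$. The trivial subgroup is allowed.

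\begin{theorem}[\cite{BJ25}, Theorem A]\label{thm:BJ}
  There is a cscK metric in $c_1(L)$ if and only if $\beta\ge0$ on
  $\cM^1$, with equality only on measures of product type.
\end{theorem}

\begin{definition}
  A probability measure $\mu$ on $\Xan$ is \emph{skeletal} if there are
  log smooth models $(Y_i,D_i)$, $i=1,2,\dots$, such that
  $\mu\big(\bigcup_i\QM(Y_i,D_i)\big)=1$.
\end{definition}

For $n\ge2$ there are valuations of finite log discrepancy which are
not quasi-monomial. So a measure with $\beta(\mu)<\infty$ need not be
skeletal.

\begin{lemma}\label{lem:countable}
  If $\mu\in\cM^1$ and $\mu$-almost every point is quasi-monomial, then
  $\mu$ is skeletal.
\end{lemma}
\begin{proof}
  By (F4), the support of $\mu$ lies in the closure of a countable set
  of divisorial valuations. Choose a countable algebraically closed
  field $k\subset\bC$ over which $X$ and these divisors are defined.
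  Each of these valuations satisfies
  \begin{equation}\label{eq:universal}
    v\Big(\sum c_if_i\Big)=\min v(f_i)
  \end{equation}
  whenever $f_i\in k(X)$ and the $c_i\in\bC$ are linearly independent
  over $k$. This is a closed condition, so it holds for every valuation
  $v$ in the support of $\mu$.

  By \eqref{eq:universal}, $v$ is determined by its restriction $v_k$ to
  $k(X)$. The two have the same value group, and the residue field of
  $v$ is generated by $\bC$ and that of $v_k$. Hence $d(v)=n$ implies
  $d(v_k)=n$, and then $v_k$ is monomial on a log smooth model $(Y,D)$
  defined over $k$. The valuation of $\bC(X)$ with the same stratum and
  weights restricts to $v_k$. It is a limit of divisorial valuations
  defined over $k$, so it satisfies \eqref{eq:universal} and equals $v$.
  There are only countably many models over $k$.
\end{proof}

\section{A criterion for quasi-monomiality}

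We project $X$ to an affine space and forget the coordinates one at a
time. At each step a valuation becomes a point of a Berkovich line, and
log discrepancy measures its radius. We isolate a weak form of
minimality which survives all the projections.

\subsection{Log discrepancy and differential forms}

Let $K$ be a finitely generated field of transcendence degree $j$ over
$\bC$, let $\eta$ be a nonzero $j$-form of $K$, and let $w$ be a
valuation of $K$. Put
$$
a(w,\eta)=\sup\ w\Big(\frac{\eta}{\dlog f_1\wedge\dots\wedge\dlog f_j}\Big)
\ \in\bR\cup\{+\infty\},
$$
where $f_1,\dots,f_j$ runs over the transcendence bases of $K$. This is
an additive form of Temkin's K\"ahler seminorm \cite{Tem16}. The
following properties belong to that theory, and we give direct proofs.

\begin{lemma}\label{lem:forms}
  \begin{enumerate}
  \item If $K=\bC(X)$, then $a(w,\eta)=A(w)+w(\dv_X\eta)$.
  \item The number $a(w,\eta)$ does not change when $w$ is extended to
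    a finite extension of $K$.
  \item Let $K=K'(x)$ with $x$ transcendental over $K'$, and let $\eta'$
    be a nonzero form of top degree of $K'$. Extend $w$ to
    $\overline{K'}(x)$ and put
    $\rho(w)=\sup_{b\in\overline{K'}}w(x-b)$. Then
    $$a(w,\eta'\wedge dx)=a(w|_{K'},\eta')+\rho(w).$$
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) By definition \cite[\S5]{JM12}, $A(w)$ is the supremum of
  $w(K_{Y/X}+D)$ over the log smooth models for which $Y\to X$ is an
  isomorphism outside $D$. So $A(w)+w(\dv_X\eta)=\sup w(\eta/\eta_Y)$,
  where $\eta_Y$ generates $\Omega^n_Y(\log D)$ at the center of $w$.
  Completing local equations of $D$ by units, we can take
  $\eta_Y=\dlog y_1\wedge\dots\wedge\dlog y_n$. Conversely,
  $\dlog f_1\wedge\dots\wedge\dlog f_n$ is a regular multiple of
  $\eta_Y$ once $D$ contains the zeros and poles of the $f_i$. This
  gives the two inequalities.

  (2) Extend $w$ to $\overline K$, with valuation ring $\cO$. Let
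  $\Lambda$ be the $\cO$-module generated by the forms $\dlog f$,
  $f\in K^*$. It suffices to show that $\dlog f\in\Lambda$ for all
  $f\in\overline K^*$. We use induction on the degree $r$ of $f$ over
  $K$, and assume $r\ge2$.

  Let $P$ be the minimal polynomial of $f$. Among $0$ and the roots of
  $P',\dots,P^{(r-1)}$, choose $g$ with $w(f-g)$ largest, and put
  $y=f-g$. All elements of $K(g)$ have degree less than $r$, so $y\ne0$.
  Also $y/f$ and $g/f$ lie in $\cO$. Write $P(g+yT)=\sum c_iy^iT^i$ with
  $c_i\in K(g)$. Divide by a coefficient of least value and reduce
  modulo the maximal ideal. The result is a nonzero polynomial with the
  root $T=1$.

  This root is simple. Indeed, the residue characteristic is zero, so
  if the multiplicity were $k\ge2$, then $P^{(k-1)}$ would have a root
  $g'$ with $w(f-g')>w(y)$. Hence $w(\sum ic_iy^i)=\min w(c_iy^i)$.
  Differentiating $\sum c_iy^i=0$, we get
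  $$
  \Big(\sum ic_iy^i\Big)\dlog y=-\sum_{c_i\ne0}c_iy^i\,\dlog c_i .
  $$
  By induction $\dlog y\in\Lambda$. Therefore
  $\dlog f=(g/f)\dlog g+(y/f)\dlog y\in\Lambda$, where the first term is
  omitted if $g=0$.

  (3) By (2) we may compute in $\overline{K'}$ and $\overline{K'}(x)$.
  Transcendence bases of the form $c_1,\dots,c_{j-1},x-b$, with
  $c_i,b\in\overline{K'}$, give the inequality $\ge$. For the converse,
  factor given elements $f_1,\dots,f_j$ into constants and powers of
  linear polynomials $x-b$. Among these choose $x-b_0$ of largest value.
  For $b\ne b_0$,
  $$
  \dlog(x-b)=\frac{x-b_0}{x-b}\dlog(x-b_0)+\frac{b_0-b}{x-b}\dlog(b_0-b),
  $$
  and both coefficients have nonnegative value. So
  $\bigwedge\dlog f_i$ is a combination, with coefficients of
  nonnegative value, of forms
  $\dlog c_1\wedge\dots\wedge\dlog c_{j-1}\wedge\dlog(x-b_0)$.
\end{proof}

\subsection{Moderate valuations}

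Let $K_j=\bC(x_1,\dots,x_j)$. For a valuation of $K_j$, or of a finite
extension of it, write $a(w)=a(w,dx_1\wedge\dots\wedge dx_j)$. Let
$\cV_j$ be the set of valuations of $K_j$ with $a(w)<\infty$.

Let $N$ be a positive integer. An \emph{elementary function of size $N$}
is a function
\begin{equation}\label{eq:elementary}
  g(w)=k^{-1}\max\nolimits_l\,\big(c_l-w(Q_l)\big),
\end{equation}
where $k$ is a positive integer, $c_l\in\bR$, and the
$Q_l\in\bC[x_1,\dots,x_j]$ are finitely many nonzero polynomials of
degree at most $Nk$. Let $\cP_j(N)$ be the closure of the set of these
functions in $\bR^{\cV_j}$, for pointwise convergence. It is stable under
maxima and under adding constants. Let $\cD_j(N)$ be the set of
differences of two elements of $\cP_j(N)$. The identity
\begin{equation}\label{eq:truncate}
  \min(h_1-h_2,s)=h_1-\max(h_2,h_1-s)
\end{equation}
shows that $\cD_j(N)$ is stable under $h\mapsto\min(h,s)$ for
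$s\in\bR$.

\begin{definition}\label{def:moderate}
  A valuation $v\in\cV_j$ is \emph{moderate}, with constant $N$, if for
  every $s>0$ there is $h\in\cD_j(N)$ such that $h(v)=0$, and
  $h(w)\ge s$ for all $w\in\cV_j$ with $a(w)\le a(v)-s$.
\end{definition}

\begin{lemma}\label{lem:transfer}
  Let $u_1,u_2$ be psh for some ample classes on $X$, and let $v$
  minimize $A+u_1-u_2$ on $\{A<\infty\}$. For any transcendence basis
  $x_1,\dots,x_n$ of $\bC(X)$, the restriction $v_n$ of $v$ to $K_n$ is
  moderate.
\end{lemma}
\begin{proof}
  If $D$ is an effective divisor on $X$, then $w\mapsto-w(D)$ is psh for
  every sufficiently ample line bundle. So by Lemma~\ref{lem:forms}(1),
  $v$ minimizes $a+h$, where $h$ is a difference of two $H$-psh
  functions. We may assume that $h(v)=0$ and that the section ring of
  $H$ is generated in degree one.

  Fix a nonzero section $s_0$ of $H$ and let
  $U=H^0(X,H)/s_0\subset\bC(X)$. By (F1), $h$ is a difference of two
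  pointwise limits of functions
  $$
  g(w)=k^{-1}\max\nolimits_l\,(c_l-w(f_l)),\qquad 0\ne f_l\in U^k .
  $$
  By \eqref{eq:truncate}, the same is true of $\min(h,s)$.

  Let $r=[\bC(X):K_n]$. Given $w\in\cV_n$, extend it to
  $\overline{K_n}$ and pull it back by the $r$ embeddings of $\bC(X)$
  over $K_n$. We obtain valuations $w_1,\dots,w_r$, among which every
  extension of $w$ to $\bC(X)$ occurs. By Lemma~\ref{lem:forms}(2),
  $a(w_i)=a(w)$.

  Choose a basis of $\bC(X)$ over $K_n$. There are a nonzero polynomial
  $q$ and an integer $N_0\ge1$ such that multiplication by $qf$, for
  $f\in U$, has a matrix of polynomials of degree at most $N_0$. So the
  norm of $q^k\sum T_lf_l$ is a polynomial in the $T_l$ whose
  coefficients are polynomials of degree at most $N_0kr$. Give $T_l$ the
  weight $-c_l$. The Gauss extension of $w$ takes the value
  $kr\,w(q)-k\sum_ig(w_i)$ on this norm. Therefore
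  $w\mapsto\sum_ig(w_i)-r\,w(q)$ is elementary of size $N_0r$.

  Passing to limits and differences, we see that
  $$h_s(w)=\sum\nolimits_i\min(h(w_i),s)$$
  belongs to $\cD_n(N_0r)$. If $a(w)\le a(v)-s$, then $h(w_i)\ge s$ for
  all $i$, and $h_s(w)=rs$. On the other hand $h_s(v_n)\le(r-1)s$,
  because $v$ is one of the extensions of $v_n$. So $h_s-h_s(v_n)$ has
  the required properties.
\end{proof}

\subsection{Forgetting a coordinate}

Write $K'=K_{j-1}$ and $x=x_j$. Let $w'\in\cV_{j-1}$, extended in some
way to $\overline{K'}$. For $b\in\overline{K'}$ and $\rho\in\bR$, denote
by $[w',b,\rho]$ the Gauss extension for which $x-b$ has weight $\rho$.
By Lemma~\ref{lem:forms}(3), its restriction to $K_j$ satisfies
\begin{equation}\label{eq:disc}
  a([w',b,\rho])=a(w')+\rho .
\end{equation}

Now fix $v\in\cV_j$, extend it to $\overline{K'}(x)$, and let $v'$ be its
restriction to the field of coefficients. Then $v'\in\cV_{j-1}$ and
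$\rho(v)<\infty$. For $\rho<\rho(v)$, the disc
$$B_\rho=\{b\in\overline{K'}:\ v(x-b)\ge\rho\}$$
is not empty. For $b\in B_\rho$, the valuation $v_\rho=[v',b,\rho]$
satisfies $v_\rho(x-c)=\min(v(x-c),\rho)$ for all $c\in\overline{K'}$.
In particular it does not depend on $b$.

Regard a nonzero $Q\in\bC[x_1,\dots,x_j]$ as a polynomial in $x$, and let
$r_\rho(Q)$ be the number of its roots in $B_\rho$, with multiplicities.
Factoring $Q$ gives
\begin{equation}\label{eq:roots}
  0\le v(Q)-v_\rho(Q)\le r_\rho(Q)\,(\rho(v)-\rho).
\end{equation}
Consequently,
\begin{equation}\label{eq:lipschitz}
  0\le g(v_\rho)-g(v)\le N(\rho(v)-\rho)\qquad\text{for }g\in\cP_j(N).
\end{equation}

\begin{lemma}\label{lem:descent}
  Let $v\in\cV_j$ be moderate with constant $N$.
  \begin{enumerate}
  \item For every $\rho<\rho(v)$ there is $P\in\bC[x_1,\dots,x_j]$, of
    total degree $p\ge1$, with $r_\rho(P)\ge p/(2N)$.
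  \item The valuation $v'\in\cV_{j-1}$ is moderate with constant $8N^2$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Put $s=\rho(v)-\rho$, so that $a(v_\rho)=a(v)-s$. Take
  $h=h_1-h_2$ as in Definition~\ref{def:moderate}. By
  \eqref{eq:lipschitz} for $h_2$, we have $h_1(v_\rho)-h_1(v)\ge s$. So
  some elementary function \eqref{eq:elementary} satisfies
  $g(v_\rho)-g(v)\ge s/2$. Let $P$ be a polynomial $Q_l$ which realizes
  the maximum at $v_\rho$. Then $v(P)-v_\rho(P)\ge ks/2$, and
  \eqref{eq:roots} gives $r_\rho(P)\ge k/2\ge\deg P/(2N)$.

  (2) Let $s>0$ and take $h$ as in Definition~\ref{def:moderate}.
  Replacing it by $\min(h,s)$, assume that $h\le s$. By
  \eqref{eq:lipschitz} there is $\rho<\rho(v)$ with
  $h(v_\rho)\le s/2$. Take $P$ as in (1) for this $\rho$. Let $P_0$ be
  its leading coefficient in $x$, and $b_1,\dots,b_r$ its roots, so
  $r\le p$. For $w'\in\cV_{j-1}$ put
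  $$h'(w')=\frac1p\sum_{i=1}^rh([w',b_i,\rho]).$$

  We claim that $h'\in\cD_{j-1}(2N)$. Let $g$ be as in
  \eqref{eq:elementary}, and consider
  $$
  R=P_0^{Nk}\prod_{i=1}^r\ \sum_lT_l\,Q_l(x_1,\dots,x_{j-1},b_i+T).
  $$
  This is the resultant of $P$ and a polynomial of formal degree $Nk$ in
  $x$. It has degree $Nk$ in the coefficients of the first polynomial
  and degree $r$ in those of the second. So $R$ is a polynomial in $T$
  and the $T_l$, with coefficients in $\bC[x_1,\dots,x_{j-1}]$ of degree
  at most $2Nkp$. Give $T$ the weight $\rho$ and $T_l$ the weight
  $-c_l$. The Gauss extension of $w'$ takes on $R$ the value
  $Nk\,w'(P_0)-k\sum_ig([w',b_i,\rho])$. Hence
  $$
  w'\mapsto\frac1p\sum_ig([w',b_i,\rho])-\frac Np\,w'(P_0)
  $$
  is elementary of size $2N$. The last term does not depend on $g$, so
  the claim follows by taking limits and differences.

  If $a(w')\le a(v')-s$, then $a([w',b_i,\rho])\le a(v)-s$ by
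  \eqref{eq:disc}, and so $h'(w')=rs/p$. For $w'=v'$, at least $p/(2N)$
  of the valuations $[v',b_i,\rho]$ are equal to $v_\rho$. So
  $h'(v')\le rs/p-s/(4N)$. Thus $4N(h'-h'(v'))\in\cD_{j-1}(8N^2)$ has
  the required properties.
\end{proof}

\subsection{Counting initial forms}

\begin{lemma}\label{lem:count}
  Let $v\in\cV_{d+1}$ be moderate, and suppose that its restriction to
  $K_d$ is monomial in $x_1,\dots,x_d$. Then $d(v)=d+1$.
\end{lemma}
\begin{proof}
  We keep the above notation, with $j=d+1$. If the supremum $\rho(v)$ is
  attained at $b$, then $v=[v',b,\rho(v)]$. A Gauss extension raises
  either the rational rank or the transcendence degree of the residue
  field by one, so we are done. Suppose that the supremum is not
  attained.

  We take initial forms in the associated graded ring of $v$ on
  $\overline{K'}(x)$, which is an integral domain. Since $v'$ is
  monomial, the initial forms $\xi_1,\dots,\xi_d$ of $x_1,\dots,x_d$ are
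  algebraically independent. The initial form of a polynomial in
  $x_1,\dots,x_d$ is an element of $\bC[\xi]$ of no larger degree.
  Initial forms of elements of $\overline{K'}$ are algebraic over
  $\bC(\xi)$.

  Fix $m\ge1$. The polynomials of degree at most $m$ in
  $x_1,\dots,x_{d+1}$ have a basis $f_1=1,f_2,\dots,f_M$ whose initial
  forms $\bar f_i$ are linearly independent over $\bC$. Here
  $M=\binom{m+d+1}{d+1}$. Choose $\rho<\rho(v)$ larger than $v(x-c)$ for
  every root $c$ of every $f_i$. For such $c$ and for $b\in B_\rho$, the
  elements $x-c$ and $b-c$ have the same initial form. Therefore
  $f_i(b)\in\overline{K'}$ has initial form $\bar f_i$. In particular,
  $F=\bC(\xi)(\bar f_1,\dots,\bar f_M)$ is a finite extension of
  $\bC(\xi)$.

  Take $P$ as in Lemma~\ref{lem:descent}(1), with leading coefficient
  $P_0$ and roots $b_1,\dots,b_r$. As before, the resultant
  $$R=P_0^m\prod_{l=1}^r\ \sum_iT_if_i(b_l)$$
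  is a polynomial of degree at most $2mp$ in $x_1,\dots,x_d$. Give $T_i$
  the weight $-v(f_i)$. The initial form $\bar R\in\bC[\xi,T]$ is nonzero
  and has degree at most $2mp$ in $\xi$. Each root in $B_\rho$
  contributes to it the same factor $\ell=\sum T_i\bar f_i$.

  Let $Z\in\bC[\xi][T]$ be the primitive polynomial proportional to the
  norm of $\ell$ from $F$ to $\bC(\xi)$. Since $\bar f_1=1$, the
  conjugates of $\ell$ are pairwise non-proportional, and $Z$ is their
  product times an element of $\bC[\xi]$. By Gauss's lemma,
  $Z^{r_\rho(P)}$ divides $\bar R$ in $\bC[\xi,T]$. Hence
  $$\deg_\xi Z\le 2mp/r_\rho(P)\le4Nm .$$

  Choose a point $z\in\bC^d$ near which all conjugates of the algebraic
  functions $\bar f_i$ are holomorphic. Let $0\ne c\in\bC^M$. Then
  $\ell(c)\ne0$, so $Z(\xi,c)$ is a nonzero polynomial of degree at most
  $4Nm$. Near $z$ it is a holomorphic multiple of $\ell(c)$. Thus
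  $\ell(c)$ vanishes at $z$ to order at most $4Nm$. In other words, the
  map which takes $c$ to the jet of order $4Nm$ of $\ell(c)$ is
  injective, and
  $$\binom{m+d+1}{d+1}\le\binom{4Nm+d}{d}.$$
  This is false for large $m$.
\end{proof}

\begin{theorem}\label{thm:qm}
  Let $u_1,u_2$ be psh for some ample classes on $X$. Every valuation
  which minimizes $A+u_1-u_2$ on $\{A<\infty\}$ is quasi-monomial.
\end{theorem}
\begin{proof}
  Let $v$ be a minimizer, and suppose that $d=d(v)<n$. Choose
  $x_1,\dots,x_d$ to consist of elements with $\bQ$-independent values
  and of units with algebraically independent residues. Then $v$ is
  monomial on $K_d$. Complete these to a transcendence basis. By
  Lemmas~\ref{lem:transfer} and~\ref{lem:descent}(2), the restrictions
  of $v$ to $K_n,\dots,K_{d+1}$ are moderate. Lemma~\ref{lem:count} gives
  $d(v)\ge d+1$, a contradiction.
\end{proof}

\section{Minimizers of the Mabuchi functional}

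Fix $\theta\in N^1(X)$. Write $\omega_t=\omega+t\theta$ and
$V_t=V_{\omega_t}$, and let
$$
\kappa=\frac{n\,(\theta\cdot\omega^{n-1})}{(\omega^n)},\qquad
\text{so that}\quad V_t/V_0=1+\kappa t+O(t^2).
$$
We only consider $t\ge0$ for which $\omega_t$ is ample. To
$\varphi\in\cE^1(\omega)$ and $t>0$ we attach the functional
$$
F_t(\nu)=\|\nu\|_{\omega_t}+\int(\varphi+tA)\,d\nu,\qquad\nu\in\cM^1 .
$$
For $\theta=K_X$, passing from $(\omega,\varphi)$ to
$(\omega_t,\varphi+tA)$ amounts to adding $t$ times the relative log
canonical class to the polarization of a test configuration. We
therefore think of a minimizer of $F_t$ as the volume form at time $t$
of the K\"ahler--Ricci flow starting from~$\varphi$.

\begin{lemma}\label{lem:EL}
  Let $\cC\subset\cM^1$ be convex, and let $f$ be integrable for all
  measures in $\cC$. Suppose that $\nu$ minimizes
  $\|\nu\|_\omega+\int f\,d\nu$ on $\cC$, and let $u\in\cE^1(\omega)$ be
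  a potential of $\nu$. Then $\int(f-u)\,d\nu'\ge\int(f-u)\,d\nu$ for
  all $\nu'\in\cC$.
\end{lemma}
\begin{proof}
  Let $\nu_\epsilon=(1-\epsilon)\nu+\epsilon\nu'$. By (F2) it has a
  potential $u_\epsilon$ with $u_\epsilon\to u$ as $\epsilon\to0$. We
  have
  $$
  \|\nu_\epsilon\|_\omega=E_\omega(u_\epsilon)-\int u_\epsilon\,d\nu_\epsilon
  \le\|\nu\|_\omega-\epsilon\int u_\epsilon\,d(\nu'-\nu).
  $$
  So minimality gives $\int(f-u_\epsilon)\,d(\nu'-\nu)\ge0$. Now let
  $\epsilon\to0$.
\end{proof}

We will approximate by finite-dimensional problems. Let
$\Sigma\subset\Xdiv$ be finite and nonempty. For $g\in\bR^\Sigma$ put
$$e_\omega(g)=\min_m\Big(\|m\|_\omega+\int g\,dm\Big),$$
where $m$ runs over the probability measures on $\Sigma$. The next lemma
is standard.

\begin{lemma}\label{lem:envelope}
  The minimizer $m=m_\omega(g)$ is unique and continuous in
  $(\omega,g)$. The function $e_\omega$ is differentiable, with gradient
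  $m_\omega(g)$. There is a unique $u\in\cE^1(\omega)$ such that
  \begin{equation}\label{eq:contact}
    u\le g\text{ on }\Sigma,\qquad
    \MA_\omega(u)\text{ is carried by }\{v\in\Sigma:u(v)=g(v)\}.
  \end{equation}
  This function, denoted by $P_\omega(g)$, is the largest $\omega$-psh
  function which is at most $g$ on $\Sigma$. It is a potential of
  $m_\omega(g)$, and $E_\omega(P_\omega(g))=e_\omega(g)$.
\end{lemma}
\begin{proof}
  Let $m$ be a minimizer, with potential $u$ normalized by
  $\int(g-u)\,dm=0$. Then $E_\omega(u)=e_\omega(g)$, and
  \eqref{eq:contact} holds by Lemma~\ref{lem:EL}.

  Conversely, let $u$ satisfy \eqref{eq:contact} and put
  $m=\MA_\omega(u)$. Let $u'$ be $\omega$-psh with $u'\le g$ on $\Sigma$.
  Then $u''=\max(u,u')$ agrees with $u$ on the support of $m$, so
  $J_m(u'')\le J_m(u)=0$. By (F2), $u''=u$. So $u$ is the largest such
  function, and both uniqueness statements follow. The minimized
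  expression is continuous in $(\omega,g,m)$ by (F3), and affine in $g$.
  So uniqueness of the minimizer implies its continuity and the formula
  for the gradient.
\end{proof}

We call $g$ \emph{tight} if $g=P_\omega(g)$ on $\Sigma$. Tight functions
are exactly the restrictions to $\Sigma$ of the potentials of
probability measures on $\Sigma$. So they form a compact set modulo
constants.

\begin{lemma}\label{lem:BM}
  Fix $v\in\Sigma$. Suppose that the function
  $$(\omega,g)\mapsto\big(V_\omega\cdot m_\omega(g)(v)\big)^{1/n}$$
  is positive at both ends of a segment. Then it is at least the linear
  interpolation of these two values along the segment.
\end{lemma}
\begin{proof}
  By continuity we may assume that the two ends and the intermediate
  point are rational. Choose a smooth test configuration $\cX\to\bP^1$
  for $X$, dominating $X\times\bP^1$, such that $\Sigma$ is contained in
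  the set of valuations $v_i$ attached to the components of
  $\cX_0=\sum b_iE_i$; see \cite[Theorem~4.6]{BHJ17}. Extend $g$ to the
  remaining $v_i$ by a large rational constant. By \eqref{eq:contact},
  this changes neither $P_\omega(g)$ nor $m_\omega(g)$ at our three
  points.

  The class $\cL=\omega_\cX+\sum b_ig(v_i)E_i$ is linear in $(\omega,g)$,
  where $\omega_\cX$ is the pullback of $\omega$. After adding a large
  constant to $g$, the pair $(\cX,\cL)$ is a big model in the sense of
  \cite{Li23}. By \cite[Theorem~1.1]{Li23}, the Monge--Amp\`ere measure
  of its psh envelope is given by restricted volumes:
  $$V_\omega^{-1}\sum b_i\vol_{\cX|E_i}(\cL)\,\delta_{v_i}.$$
  The envelope is at most $g(v_i)$ at $v_i$, with equality if $E_i$ is
  not in the stable base locus. So it satisfies \eqref{eq:contact}, and
  $V_\omega\cdot m_\omega(g)(v_i)=b_i\vol_{\cX|E_i}(\cL)$.

  This restricted volume is positive exactly when $E_i$ is not contained
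  in the augmented base locus of $\cL$. Such classes form a convex cone,
  on which $\vol_{\cX|E_i}^{1/n}$ is concave
  \cite[Theorems A and C]{ELMNP09}.
\end{proof}

The next lemma extends a bound for the masses from a short time to a
long one. Its constants do not depend on $\Sigma$.

\begin{lemma}\label{lem:extrapolate}
  Let $g\in\bR^\Sigma$ be tight for $\omega$, and put
  $m_s=m_{\omega_s}(g+sA)$. Suppose that $0<\tau<t$, $c\ge0$ and
  $m_\tau\le(1+c\tau)m_0$. Then
  $$
  m_t\le\frac{V_0}{V_t}\left(1+\frac t\tau
    \Big(\big((1+c\tau)V_\tau/V_0\big)^{1/n}-1\Big)\right)^nm_0 .
  $$
\end{lemma}
\begin{proof}
  Let $S\subset\Sigma$ be the support of $m_0$. We first show that $m_t$
  is carried by $S$. Let $u_s$ be the largest $\omega_s$-psh function
  which is at most $g+sA$ on $S$. Both $m_0$ and $m_\tau$ are carried by
  $S$, so \eqref{eq:contact} shows that $u_s=P_{\omega_s}(g+sA)$ for
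  $s=0$ and $s=\tau$.

  Put $\lambda=\tau/t$. The function $(1-\lambda)u_0+\lambda u_t$ is
  $\omega_\tau$-psh and is at most $g+\tau A$ on $S$. Therefore
  $$
  (1-\lambda)u_0+\lambda u_t\le u_\tau\le g+\tau A
  \qquad\text{on }\Sigma .
  $$
  Since $u_0=g$ on $\Sigma$, we get $u_t\le g+tA$ on all of $\Sigma$. By
  \eqref{eq:contact} again, $u_t=P_{\omega_t}(g+tA)$, and $m_t$ is
  carried by $S$.

  So if $m_t(v)>0$, then $m_0(v)>0$, and Lemma~\ref{lem:BM} gives
  $$
  (1-\lambda)\big(V_0m_0(v)\big)^{1/n}+\lambda\big(V_tm_t(v)\big)^{1/n}
  \le\big(V_\tau m_\tau(v)\big)^{1/n}
  \le\big((1+c\tau)V_\tau m_0(v)\big)^{1/n}.
  $$
  This is the required inequality at $v$. It also shows that the
  quantity raised to the $n$-th power in the statement is positive, so
  the inequality holds as well where $m_t(v)=0$.
\end{proof}

To cover several normalizations of stability at once, we allow a
perturbation of the Mabuchi functional. The basic case is $\Gamma=0$,
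$C=0$.

\begin{definition}
  A continuous function $\Gamma:\cE^1(\omega)\to\bR$ is
  \emph{admissible}, with constant $C\ge0$, if it is invariant under
  adding constants and $\Gamma+CE_\omega$ is nondecreasing.
\end{definition}

\begin{theorem}\label{thm:comparison}
  Let $\Gamma$ be admissible with constant $C$. Suppose that $\varphi$
  minimizes $M_\theta+\Gamma$ on $\cE^1(\omega)$, and let
  $\mu=\MA_\omega(\varphi)$. For every $t>0$ such that $\omega_t$ is
  ample, $F_t$ has a minimizer $\nu_t\in\cM^1$ with
  $$
  \nu_t\le c_t\,\mu,\qquad\text{where}\quad
  c_t=\frac{V_0}{V_t}\Big(1+\frac{(C+\kappa)\,t}{n}\Big)^n=1+Ct+O(t^2).
  $$
\end{theorem}
\begin{proof}
  Differentiating $M_\theta$ would require second derivatives of the
  energy. We avoid them by replacing $M_\theta$ with a difference
  quotient, in the spirit of the approximate Mabuchi functionals used in
  \cite{DZ25}.

  \smallskip\noindent\emph{Step 1. A finite-dimensional problem.}
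  Let $\Sigma_0\subset\Xdiv$ be finite and let $\eta>0$. The function
  $\Gamma_\eta=\Gamma+\eta J_\mu$ is admissible with constant $C+\eta$.
  Put $I=(M_\theta+\Gamma)(\varphi)$; this number is finite because
  $M_\theta(0)=0$. By (F4) there is a divisorial measure whose potential
  satisfies $M_\theta+\Gamma_\eta<I+\eta^2$. Let $\Sigma$ be the union of
  its support and $\Sigma_0$. For $\tau>0$ and $g\in\bR^\Sigma$ define
  $$
  \Phi_\tau(g)=\frac{e_{\omega_\tau}(g+\tau A)-e_\omega(g)}{\tau}
  +\Gamma_\eta(P_\omega(g)).
  $$
  This function is continuous and invariant under adding constants.
  Replacing $g$ by $P_\omega(g)|_\Sigma\le g$ changes neither
  $P_\omega(g)$ nor $e_\omega(g)$, so it does not increase $\Phi_\tau$.
  Hence $\Phi_\tau$ attains its minimum over $\bR^\Sigma$ at a tight
  function.

  Write $m_s=m_{\omega_s}(g+sA)$. By the definition of $e$, the
  difference quotient in $\Phi_\tau$ lies between the values of
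  $$\Ent(m)+\tau^{-1}\big(\|m\|_{\omega_\tau}-\|m\|_\omega\big)$$
  at $m=m_\tau$ and at $m=m_0$. As $\tau\to0$, we have $m_\tau\to m_0$
  uniformly for tight $g$. So by (F3), $\Phi_\tau(g)$ converges to
  $(M_\theta+\Gamma_\eta)(P_\omega(g))$ uniformly for tight $g$.

  Fix $\tau<\min(\eta,t)$ for which the error is less than $\eta^2$. Let
  $g$ be a tight minimizer of $\Phi_\tau$, and put $\psi=P_\omega(g)$.
  Then $(M_\theta+\Gamma_\eta)(\psi)<I+3\eta^2$, while
  $(M_\theta+\Gamma)(\psi)\ge I$. Therefore
  \begin{equation}\label{eq:close}
    J_\mu(\psi)<3\eta .
  \end{equation}

  \smallskip\noindent\emph{Step 2. The first variation.}
  Let $g_\epsilon$ be obtained from $g$ by lowering its value at one
  point $v\in\Sigma$ by $\epsilon>0$. Since $P_\omega(g_\epsilon)\le\psi$,
  admissibility gives
  $$
  \Gamma_\eta(P_\omega(g_\epsilon))-\Gamma_\eta(\psi)
  \le(C+\eta)\big(e_\omega(g)-e_\omega(g_\epsilon)\big).
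  $$
  By the gradient formula of Lemma~\ref{lem:envelope},
  $$
  0\le\Phi_\tau(g_\epsilon)-\Phi_\tau(g)\le
  \epsilon\Big(\frac{m_0(v)-m_\tau(v)}{\tau}+(C+\eta)m_0(v)\Big)
  +o(\epsilon).
  $$
  So $m_\tau\le(1+(C+\eta)\tau)m_0$. By Lemma~\ref{lem:extrapolate},
  \begin{equation}\label{eq:dominated}
    m_t\le c'\,m_0,
  \end{equation}
  where $c'$ depends only on $\eta$ and $\tau$, for our fixed $t$. Since
  $\tau<\eta$, we have $c'\to c_t$ as $\eta\to0$.

  \smallskip\noindent\emph{Step 3. Passage to the limit.}
  The pairs $j=(\Sigma_0,\eta)$ form a directed set, with $\Sigma_0$
  increasing and $\eta$ decreasing. Denote the corresponding
  $\psi,m_0,m_t,c'$ by $\varphi_j,\mu_j,\nu_j,c'_j$. Normalize $g$ so
  that $\sup\varphi_j=\sup\varphi$. By \eqref{eq:close} and (F2),
  $\varphi_j\to\varphi$ in $\cE^1(\omega)$ and $\mu_j\to\mu$ in $\cM^1$.
  After passing to a subnet, $\nu_j$ converges weakly to a probability
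  measure $\nu$. By \eqref{eq:dominated}, $\nu\le c_t\mu$.

  The positive measures $\pi_j=c'_j\mu_j-\nu_j$ converge weakly to
  $\pi=c_t\mu-\nu$. If $f\ge\varphi$ is continuous, then
  $\varphi_j\le f+o(1)$ by (F1). Taking the infimum over such $f$, we get
  $\limsup\int\varphi_j\,d\pi_j\le\int\varphi\,d\pi$. On the other hand,
  $\int\varphi_j\,d\mu_j\to\int\varphi\,d\mu$ by (F2). Subtracting, we
  obtain
  $$\liminf\int\varphi_j\,d\nu_j\ge\int\varphi\,d\nu .$$

  Let $\nu'$ be a divisorial measure. For large $j$ it is carried by
  $\Sigma$. Since $g=\varphi_j$ on $\Sigma$, the definition of $\nu_j$
  gives
  $$
  \|\nu_j\|_{\omega_t}+\int(\varphi_j+tA)\,d\nu_j\le
  \|\nu'\|_{\omega_t}+\int(\varphi_j+tA)\,d\nu' .
  $$
  Energy and entropy are weakly lower semicontinuous, so in the limit
  $F_t(\nu)\le F_t(\nu')$. In particular $\nu\in\cM^1$. By (F2) and (F4)
  the inequality extends to all $\nu'\in\cM^1$. We take $\nu_t=\nu$.
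\end{proof}

Putting the two halves of the argument together, we arrive at the main
result.

\begin{theorem}\label{thm:main}
  Let $X$ be a smooth complex projective variety, $\omega$ an ample
  class, and $\theta\in N^1(X)$ any class. Let $\Gamma$ be admissible,
  for example $\Gamma=0$. If $\varphi$ minimizes $M_\theta+\Gamma$ on
  $\cE^1(\omega)$, then $\MA_\omega(\varphi)$ is skeletal.
\end{theorem}
\begin{proof}
  Let $\mu$ and $\nu_t$ be as in Theorem~\ref{thm:comparison}, and let
  $u_t\in\cE^1(\omega_t)$ be a potential of $\nu_t$. Note that
  $\Ent(\nu_t)<\infty$. Apply Lemma~\ref{lem:EL} to the class $\omega_t$,
  the function $f=\varphi+tA$, and the set $\cC$ of measures in $\cM^1$
  of finite entropy. Taking $\nu'=\delta_w$, we get
  $$
  (\varphi+tA-u_t)(w)\ge\int(\varphi+tA-u_t)\,d\nu_t
  \qquad\text{whenever }A(w)<\infty .
  $$
  Hence $\nu_t$ is carried by the Borel set $Z_t$ of valuations which
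  minimize $A+t^{-1}\varphi-t^{-1}u_t$ on $\{A<\infty\}$. By
  Theorem~\ref{thm:qm}, all of them are quasi-monomial. Since
  $\nu_t\le c_t\mu$, we have $\mu(Z_t)\ge1/c_t$, and this tends to $1$ as
  $t\to0$. So $\mu$-almost every point is quasi-monomial, and
  Lemma~\ref{lem:countable} finishes the proof.
\end{proof}

\section{Optimal destabilizers and cscK metrics}

From now on $\omega=c_1(L)$ for an ample line bundle $L$. We say that
$\mu\in\cM^1$ \emph{computes} $\sigma$ if $\|\mu\|_\omega>0$ and
$\beta(\mu)=\sigma\|\mu\|_\omega$. Part (1) of the next theorem is the
new statement. Part (2) is the compactness argument of \cite{BBJ21}
combined with known slope formulas, and is included for completeness.

\begin{theorem}\label{thm:optimal}
  Let $(X,L)$ be a polarized manifold with stability threshold $\sigma$.
  \begin{enumerate}
  \item Every measure computing $\sigma$ is skeletal.
  \item If $\sigma\le0$, then such a measure exists.
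  \end{enumerate}
\end{theorem}
\begin{proof}
  (1) By homogeneity, $\nabla_\omega\|\mu\|_\omega=\|\mu\|_\omega$. So for
  $\theta=K_X-\sigma\omega$ we have
  $\beta_\theta=\beta-\sigma\|\cdot\|_\omega\ge0$. A potential of a
  measure computing $\sigma$ therefore minimizes $M_\theta$, and
  Theorem~\ref{thm:main} applies.

  (2) Fix a K\"ahler form in $c_1(L)$. Let
  $\mathbf E,\mathbf I,\mathbf J,\mathbf M$ be the usual functionals on
  its finite energy potentials, normalized to vanish at $0$, and let
  $d_1$ be the Darvas metric. As $\sigma\le0$, the functional
  $\mathbf M_\sigma=\mathbf M-\sigma(\mathbf I-\mathbf J)$ is the Mabuchi
  functional twisted by a semipositive form. It is lower semicontinuous
  and convex along psh geodesics, and its sublevel sets meet closed
  $d_1$-balls in compact sets \cite{BDL17}.

  Each $u\in\cE^1(\omega)$ corresponds to a maximal geodesic ray from
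  $0$. Along this ray the slopes at infinity of $\sup$, $\mathbf E$,
  $\mathbf I-\mathbf J$ and $\mathbf M$ are $\sup u$, $E_\omega(u)$,
  $\|\MA_\omega(u)\|_\omega$ and $M_{K_X}(u)$. Along every other geodesic
  ray from $0$ the slope of $\mathbf M$ is $+\infty$. See
  \cite{BBJ21,Li22} and \cite[Theorem~C]{BJ25}.

  By these formulas and the definition of $\sigma$, no inequality
  $\mathbf M_\sigma\ge\epsilon(\mathbf I-\mathbf J)-\text{const}$ with
  $\epsilon>0$ can hold. So there are potentials $\psi_j$ with
  $\sup\psi_j=0$ and
  $$
  \mathbf M_\sigma(\psi_j)\le j^{-1}(\mathbf I-\mathbf J)(\psi_j)-j
  \le nT_j/j-j,\qquad T_j=d_1(0,\psi_j)=-\mathbf E(\psi_j).
  $$
  Since $\mathbf M_\sigma$ is bounded below on balls, $T_j\to\infty$. At
  time $s$, the unit speed geodesic from $0$ to $\psi_j$ has $\sup=0$,
  $\mathbf E=-s$ and $\mathbf M_\sigma\le ns/j$. By the Arzel\`a--Ascoli
  theorem, a subsequence converges to a geodesic ray with $\sup=0$,
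  $\mathbf E=-s$ and $\mathbf M\le\mathbf M_\sigma\le0$. This ray must be
  maximal. The corresponding $u$ has $\sup u=0$ and $E_\omega(u)=-1$, so
  it is not constant, and $\MA_\omega(u)$ computes $\sigma$.
\end{proof}

For Dirac masses we obtain a version, valid for every polarization, of
the quasi-monomiality results of \cite{Xu20,BLX22} for Fano manifolds.

\begin{corollary}
  If $\delta_v$ computes $\sigma$, then $v$ is quasi-monomial. In
  particular, if $\sigma\ge0$, then every valuation $v$ with
  $A(v)<\infty$ and $\beta(\delta_v)=0$ is quasi-monomial.
\end{corollary}

We can now reduce the class of test objects in Theorem~\ref{thm:BJ}.

\begin{theorem}\label{thm:YTD}
  For a polarized manifold $(X,L)$, the following are equivalent:
  \begin{enumerate}
  \item there is a cscK metric in $c_1(L)$;
  \item $\beta(\mu)\ge0$ for every skeletal measure $\mu$ of finite
    energy, with equality only if $\mu$ is of product type.
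  \end{enumerate}
\end{theorem}
\begin{proof}
  Theorem~\ref{thm:BJ} shows that (1) implies (2). Assume (2).
  Divisorial measures are skeletal, so $\beta\ge0$ on all of $\cM^1$ by
  (F3) and (F4). Let $\mu\in\cM^1$ satisfy $\beta(\mu)=0$. Its potential
  minimizes $M_{K_X}$, so $\mu$ is skeletal by Theorem~\ref{thm:main}.
  By (2) it is of product type. Now Theorem~\ref{thm:BJ} gives (1).
\end{proof}

\begin{remark}
  The threshold $\sigma$ is normalized by $\|\cdot\|_\omega$, but other
  norms can be used. For $c\ge0$, the functions $c\,(\sup u-E_\omega(u))$
  and $c\inf_{b\in\bR}d_1(u,b)$ are admissible with constant $c$, where
  $d_1$ is now the non-Archimedean Darvas metric. So
  Theorem~\ref{thm:main} also applies to the destabilizers which are
  optimal for the $J$-norm or for the $L^1$-norm. It does not directly
  cover the $L^2$-optimal destabilizer of \cite{Xia21}.
\end{remark}

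On a reductive variety, one cone of valuations carries all equivariant
degenerations. In general our argument gives countably many cone
complexes, and we do not know whether finitely many suffice. We also
make no claim of finite generation. By the example of \cite{Liu26}, the
skeletal measures in Theorem~\ref{thm:YTD} cannot be replaced by the
measures of test configurations.

\begin{thebibliography}{ELMNP09}

\bibitem[AK05]{AK05}
V.~Alexeev and L.~Katzarkov, \emph{On K-stability of reductive
varieties}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem[BBJ21]{BBJ21}
R.~Berman, S.~Boucksom, and M.~Jonsson, \emph{A variational approach to
the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34}
(2021).

\bibitem[BDL17]{BDL17}
R.~Berman, T.~Darvas, and C.~H. Lu, \emph{Convexity of the extended
K-energy and the large time behavior of the weak Calabi flow}, Geom.
Topol. \textbf{21} (2017).

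\bibitem[BHJ17]{BHJ17}
S.~Boucksom, T.~Hisamoto, and M.~Jonsson, \emph{Uniform K-stability,
Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst.
Fourier \textbf{67} (2017).

\bibitem[BJ22]{BJ22}
S.~Boucksom and M.~Jonsson, \emph{Global pluripotential theory over a
trivially valued field}, Ann. Fac. Sci. Toulouse Math. \textbf{31}
(2022).

\bibitem[BJ23]{BJ23}
S.~Boucksom and M.~Jonsson, \emph{A non-Archimedean approach to
K-stability, II: divisorial stability and openness}, J. Reine Angew.
Math. \textbf{805} (2023).

\bibitem[BJ25]{BJ25}
S.~Boucksom and M.~Jonsson, \emph{On the Yau--Tian--Donaldson conjecture
for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[BLX22]{BLX22}
H.~Blum, Y.~Liu, and C.~Xu, \emph{Openness of K-semistability for Fano
varieties}, Duke Math. J. \textbf{171} (2022).

\bibitem[CC21]{CC21}
X.~Chen and J.~Cheng, \emph{On the constant scalar curvature K\"ahler
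metrics, I and II}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[DL23]{DL23}
R.~Dervan and E.~Legendre, \emph{Valuative stability of polarised
varieties}, Math. Ann. \textbf{385} (2023).

\bibitem[Don02]{Don02}
S.~K. Donaldson, \emph{Scalar curvature and stability of toric
varieties}, J. Differential Geom. \textbf{62} (2002).

\bibitem[DZ25]{DZ25}
T.~Darvas and K.~Zhang, \emph{A YTD correspondence for constant scalar
curvature metrics}, preprint, 2025.

\bibitem[ELMNP09]{ELMNP09}
L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, M.~Nakamaye, and M.~Popa,
\emph{Restricted volumes and base loci of linear series}, Amer. J. Math.
\textbf{131} (2009).

\bibitem[JM12]{JM12}
M.~Jonsson and M.~Musta\c t\u a, \emph{Valuations and asymptotic
invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62}
(2012).

\bibitem[Li22]{Li22}
C.~Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci.
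\'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[Li23]{Li23}
C.~Li, \emph{K-stability and Fujita approximation}, Birational geometry,
K\"ahler--Einstein metrics and degenerations, Springer Proc. Math. Stat.
\textbf{409}, 2023; arXiv:2102.09457.

\bibitem[Liu26]{Liu26}
J.~Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture},
arXiv:2608.19301.

\bibitem[LXZ22]{LXZ22}
Y.~Liu, C.~Xu, and Z.~Zhuang, \emph{Finite generation for valuations
computing stability thresholds and applications to K-stability}, Ann. of
Math. \textbf{196} (2022).

\bibitem[Tem16]{Tem16}
M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich
analytic spaces}, Nonarchimedean and tropical geometry, Simons Symposia,
Springer, 2016.

\bibitem[Tru26]{Tru26}
A.~Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture
through special Fujita approximations}, arXiv:2605.30063.

\bibitem[Xia21]{Xia21}
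M.~Xia, \emph{On sharp lower bounds for Calabi-type functionals and
destabilizing properties of gradient flows}, Anal. PDE \textbf{14}
(2021).

\bibitem[Xu20]{Xu20}
C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math.
\textbf{191} (2020).

\bibitem[ZV26]{ZV26}
\emph{Zhou valuations, asymptotic jumping numbers and
quasi-monomiality}, preprint, arXiv:2612.49227.

\end{thebibliography}

\end{document}
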